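\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\N{\mathbb N}\def\E{\mathbb E}\def\P{\mathbb P}
\def\F{\mathscr F}\def\K{\mathscr K}\def\d{\mathrm d}\def\e{\mathrm e}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}\def\bA{\mathbf A}

\title{\bf Path-by-Path Uniqueness and Stochastic Flows for Evolution Equations in Hilbert Spaces with Bounded Measurable Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Consider the equation $\d X_t=\{-AX_t+b(t,X_t)\}\d t+\d W_t$ on a Hilbert space, where $W$ is a cylindrical Brownian motion, $A^{-\alpha}$ is of trace class for some $\alpha<1$, and $b$ is only bounded and Borel. We prove that, outside a single null set of noise paths, it has exactly one solution for every initial time and every initial point. This extends Davie's theorem to infinite dimensions with no condition on the components of $b$, and removes the exceptional set of initial points from the strong uniqueness theorem of Da Prato, Flandoli, Priola and R\"ockner. Moreover, the solutions form a flow which is H\"older continuous of every order less than $1$ on bounded sets. The proof rests on a matrix-valued, dimension-free version of the argument behind the Bernstein-type inequality of Wang, Wu and Zhu.
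\end{abstract}

\section{Introduction}

Since the works of Zvonkin \cite{Z} and Veretennikov \cite{V}, it is known that an additive Brownian noise makes a differential equation on $\R^d$ with bounded measurable drift strongly well-posed. Answering a question of Krylov, Davie \cite{D} proved the stronger \emph{path-by-path uniqueness}: for almost every Brownian path, the resulting deterministic equation has only one solution. No adaptedness is required of the solutions here. See \cite{S} for another proof, and \cite{SW} for examples separating this property from pathwise uniqueness.

In this paper we prove both theorems for stochastic evolution equations in Hilbert spaces. To compare with earlier results, we begin with the stochastic heat equation driven by space-time white noise. Let $H=L^2((0,1);\R^d)$, let $\Delta$ be the Dirichlet Laplacian, let $W$ be a cylindrical Brownian motion on $H$, and consider
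\begin{equation}\label{SHE}
\d X_t=\{\Delta X_t+b(t,X_t)\}\d t+\d W_t,\ \ t\in[s,T],\ \ X_s=x,
\end{equation}
where $b:[0,T]\times H\to H$ is bounded and Borel. The closest known results are the following, of which the last three concern more general operators than $\Delta$.

\begin{enumerate}
\item[$\bullet$] When $d=1$ and $b$ is local, i.e.\ $b(t,x)(\xi)$ depends on $x$ only through $x(\xi)$, strong well-posedness is due to Gy\"ongy and Pardoux \cite{GP}. For such drifts and the equation on the real line, Butkovsky and Mytnik \cite{BM} proved path-by-path uniqueness and constructed a flow.
\item[$\bullet$] When $b$ is H\"older continuous, Da Prato and Flandoli \cite{DF} proved pathwise uniqueness for every $x$. See \cite{W} for Dini continuous drifts, and \cite{ABGS} for recent progress on H\"older drifts with coloured noise.
\item[$\bullet$] When $b$ is merely measurable and independent of time, Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR1,DFPR2} proved pathwise uniqueness for $\mu$-a.e.\ $x$, where $\mu$ is the invariant Gaussian measure of the linear equation.
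\item[$\bullet$] When $b$ is measurable and its components in the eigenbasis decay faster than exponentially, Wresch \cite{Wr} proved path-by-path uniqueness.
\end{enumerate}

These results leave two questions for a general bounded measurable drift, and to our knowledge both have remained open. Does pathwise uniqueness hold for \emph{every} $x$? Does Davie's theorem hold? Concerning the first one, note that $\mu$ is the law of a multiple of the Brownian bridge, so a $\mu$-null set may contain all smooth initial data.

Theorem \ref{T1} answers both questions. It is a special case of Theorems \ref{TA} and \ref{TB} below, because the eigenvalues of $-\Delta$ grow like $i^2$, so that assumption {\bf (A)} holds for any $\alpha>\frac12$. For $\theta\in(0,1)$ we use the continuous increasing function
$$\psi_\theta(r):=r\exp\big[\log^\theta(\e+r^{-1})\big],\ \ r>0,\qquad \psi_\theta(0):=0,$$
which is $o(r^{1-\eps})$ as $r\downarrow0$ for any $\eps>0$.

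\begin{thm}\label{T1} Let $b:[0,T]\times H\to H$ be bounded and Borel.
\begin{enumerate}
\item[$(1)$] For almost every path of $W$, the equation \eqref{SHE} has a unique continuous mild solution $(\Phi_{s,t}(x))_{t\in[s,T]}$ for all $(s,x)\in[0,T]\times H$ simultaneously.
\item[$(2)$] Strong existence and pathwise uniqueness hold for every initial distribution.
\item[$(3)$] For any $\theta\in(\frac34,1)$ and $R>0$ there is an a.s.\ finite random variable $C$ such that
$$\sup_{0\le s\le t\le T}|\Phi_{s,t}(x)-\Phi_{s,t}(y)|\le C\psi_\theta(|x-y|),\ \ |x|,|y|\le R.$$
\end{enumerate}
\end{thm}

Our starting point is the Bernstein-type inequality \cite[Corollary 3.2]{WWZ}, which Wang, Wu and Zhu derived to find sharp Wasserstein rates for empirical measures of diffusions. By L.\ Wu's deviation inequality \cite{Wu}, the tails of $\int_0^tg(X_r)\d r$ are governed by the quadratic form $h\mapsto\mu(gh^2)$. The idea of \cite{WWZ} is to integrate by parts in this form, so that the bound involves only a vector field whose divergence is $g$, and not $g$ itself. We apply this idea to $g=\nabla b$, which drives the linearized equation, so that only $\|b\|_\infty$ remains. Three further steps are then needed.

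Firstly, $\nabla b$ is a matrix, and the Sobolev inequality which closes the estimate in \cite{WWZ} depends on the dimension. We use tensor-valued test functions and the $L^2$-identity for the Gaussian divergence instead. Energy estimates for expected products of derivatives were used in finite dimensions in \cite{BFGM}. To avoid a loss depending on the dimension, we add to the linearized system one scalar coordinate which dominates the squared norm.

Secondly, Kolmogorov's continuity criterion fails on $H$, so moment bounds for two initial points do not produce a flow. We move a supremum over a ball of $H$ inside the expectation by an induction which doubles the length of the time interval (Lemma \ref{LM}). The covering of the image of a ball by smaller balls used there comes from the dimension theory of attractors, see \cite{T,De}.

Thirdly, we pass from the flow to path-by-path uniqueness. Here we adapt Davie's dyadic chaining and his treatment of small open sets \cite{D}, and use the telescoping argument of Shaposhnikov \cite{S}, who credits its idea to R.\ van Handel.

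Section 2 contains the general setting and results. The dimension-free moment bounds are prepared in Section 3. Sections 4 and 5 give uniform estimates for smooth drifts and along non-adapted perturbations of the noise, and the proofs are completed in Section 6.

\section{Main results under a general framework}

\subsection{The framework}

Let $(H,\<\cdot,\cdot\>,|\cdot|)$ be a real separable Hilbert space. We write $B(x,r)$ for closed balls and $B_r:=B(0,r)$. Given $T>0$, a cylindrical Brownian motion $W$ on $H$ and a Borel map $b:[0,T]\times H\to H$, consider
\begin{equation}\label{SEE}
\d X_t=\{-AX_t+b(t,X_t)\}\d t+\d W_t.
\end{equation}
Our assumption on $A$ is that of \cite{DFPR1}.

\begin{enumerate}
\item[{\bf (A)}] $A$ is self-adjoint, and $Ae_i=\lambda_ie_i$ for an orthonormal basis $\{e_i\}_{i\ge1}$ and numbers $0<\lambda_1\le\lambda_2\le\cdots$ such that $\sum_i\lambda_i^{-\alpha}<\infty$ for some $\alpha\in(0,1)$.
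\end{enumerate}

Let $S_t:=\e^{-tA}$ and $Z_t:=\int_0^tS_{t-r}\d W_r$. Under {\bf (A)} the process $Z$ has continuous paths in $H$, see \cite[Chapter 5]{DZ}. Since $Z_t$ takes values in $H$ only if $\sum_i\lambda_i^{-1}<\infty$, assumption {\bf (A)} excludes just the endpoint $\alpha=1$, which we do not treat.

We realize $Z$ as the coordinate process on $\Omega:=C([0,T];H)$, with law $\P$ and natural filtration $(\F_t)$, and write $\|\cdot\|_p$ for the norm of $L^p(\P)$. The process
$$Z_{s,t}:=Z_t-S_{t-s}Z_s,\ \ t\in[s,T],$$
is independent of $\F_s$. For a fixed path $Z\in\Omega$, the mild form of \eqref{SEE} with initial data $(s,x)$ is the deterministic equation
\begin{equation}\label{ME}
y_t=S_{t-s}x+\int_s^tS_{t-r}b(r,y_r)\d r+Z_{s,t},\ \ t\in[s,T].
\end{equation}
A solution always means a continuous $H$-valued path satisfying \eqref{ME}.

\subsection{Path-by-path well-posedness}

\begin{thm}\label{TA} Assume {\bf (A)} and let $b$ be bounded. Then there is a Borel set $\Omega_0\subset\Omega$ with $\P(\Omega_0)=1$ such that for any $Z\in\Omega_0$ and $(s,x)\in[0,T]\times H$, the equation \eqref{ME} has a unique solution $y_t=\Phi_{s,t}(x)$. On $\Omega_0$ we have $\Phi_{s,t}=\Phi_{u,t}\circ\Phi_{s,u}$ for $s\le u\le t$, and $\Phi_{s,t}(x)$ is a Borel function of $x$ and $(Z_{s,r})_{r\in[s,t]}$.
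\end{thm}

Almost every path of a mild solution of \eqref{SEE}, on any stochastic basis, solves \eqref{ME}. Hence $\Phi_{0,t}(X_0)$ is the only mild solution with initial value $X_0$, and it is adapted to $X_0$ and $W$. So Theorem \ref{TA} gives strong existence and pathwise uniqueness for every initial distribution.

\subsection{Regularity of the flow}

\begin{thm}\label{TB} In the situation of Theorem $\ref{TA}$, the following assertions hold.
\begin{enumerate}
\item[$(1)$] For any $p\ge1$, $s\le t$ and $x,y\in H$,
\begin{equation}\label{TP}
\|\Phi_{s,t}(x)-\Phi_{s,t}(y)\|_p\le4\,\e^{252\,p\|b\|_\infty^2(t-s)}|x-y|.
\end{equation}
\item[$(2)$] There is a constant $c$ depending only on $A,T$ and $\|b\|_\infty$ such that for any $p\ge1$, $s\le t$, $x\in H$ and $r>0$,
\begin{equation}\label{MX}
\Big\|\sup_{y\in B(x,r)}|\Phi_{s,t}(y)-\Phi_{s,t}(x)|\Big\|_p\le2\,\e^{cp(t-s)}r.
\end{equation}
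\item[$(3)$] For any $\theta\in(\frac{1+\alpha}2,1)$ and $R>0$, $\P$-a.s.
$$\sup_{0\le s\le t\le T}\ \sup_{x\ne y\in B_R}\frac{|\Phi_{s,t}(x)-\Phi_{s,t}(y)|}{\psi_\theta(|x-y|)}<\infty.$$
\end{enumerate}
\end{thm}

By localization we also cover unbounded drifts of the kind studied in \cite{DFPR2}, and in particular all drifts of linear growth.

\begin{cor}\label{CU} Assume {\bf (A)} and let $b$ be bounded on bounded sets. Then $\P$-a.s., for all $s\le t$ and $x\in H$, the equation \eqref{ME} has at most one solution on $[s,t]$. If moreover
\begin{equation}\label{GR}
\<b(t,x+z),x\>\le\varphi(|z|)(1+|x|^2),\ \ t\in[0,T],\ x,z\in H,
\end{equation}
for an increasing function $\varphi\ge0$, then Theorem $\ref{TA}$ and Theorem $\ref{TB}(3)$ hold for $b$.
\end{cor}

\begin{proof} Apply the two theorems to the bounded drifts $b^{(n)}:=b1_{B_n}$, $n\in\N$, and discard the union of the null sets. Two solutions on $[s,t]$ stay in some $B_n$. So they solve the equation with drift $b^{(n)}$, extend to solutions of that equation on $[s,T]$, and hence coincide.

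Now assume \eqref{GR}. Let $y$ solve \eqref{ME} with drift $b^{(n)}$ and $|x|\le R$, and put $h=y-Z$. Summing the differential equations for $\<h_t,e_i\>^2$ over $i$ gives
$$|h_t|^2\le|h_s|^2+2\int_s^t\<b^{(n)}(r,h_r+Z_r),h_r\>\d r\le|h_s|^2+2\varphi(\|Z\|_\infty)\int_s^t(1+|h_r|^2)\d r.$$
By Gronwall's lemma, $\|y\|_\infty$ is bounded in terms of $R$ and $\|Z\|_\infty$, uniformly in $n$ and $s$. So for large $n$, the flow of $b^{(n)}$ started in $B_R$ solves the equation with drift $b$.
\end{proof}

\section{Preparations}

The change of variables $\tilde y_t=T^{-1/2}y_{Tt}$ replaces $A$ by $TA$ and $\|b\|_\infty$ by $\sqrt T\|b\|_\infty$. So from now on $T=1$. We fix $K\ge1$ with $\|b\|_\infty\le K$, a number $\theta\in(\frac{1+\alpha}2,1)$, and then
\begin{equation}\label{EX}
\beta\in(\alpha,2\theta-1),\qquad\gamma\in(\alpha/\beta,1),\qquad\eta:=\frac{1-\beta}4.
\end{equation}
Constants $c$ may change from line to line and depend only on $A,K$ and these exponents, while $c(R)$ may also depend on $R$.

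We first work on $\R^N$. All tensors carry the Euclidean (Hilbert--Schmidt) norm, and $C_b^\infty$ stands for smooth maps which are bounded together with all derivatives. Let $A_N:={\rm diag}(\lambda_1,\dots,\lambda_N)$, $\tau\in(0,1]$, $b\in C_b^\infty([0,\tau]\times\R^N;\R^N)$, and let
\begin{equation}\label{SDE}
\d X_t=\{-A_NX_t+b(t,X_t)\}\d t+\d W_t,\ \ X_0=x\in\R^N,
\end{equation}
for an $N$-dimensional Brownian motion $W$. When $b=0$, the generator is $L:=\frac12\Delta-\<A_Ny,\nabla\>$, and the law of $X_t$ is the Gaussian measure $\nu_t$ with mean $\e^{-tA_N}x$ and covariance $Q_t:=(2A_N)^{-1}(1-\e^{-2tA_N})$. For $t>0$, a vector-valued function $\phi$ and a nonnegative symmetric matrix $D$, let
$$\|\phi\|:=\|\phi\|_{L^2(\nu_t)},\qquad[\phi]_D:=\|\nabla\phi\|+\|D^{\frac12}\phi\|+t^{-\frac12}\|\phi\|,$$
where the dependence on $t$ is suppressed. The next lemma is a matrix version of the Feynman--Kac bound of \cite{Wu}. Using $\nu_t$ in place of an invariant measure allows us to start from a point.

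\begin{lem}\label{LFK} Let $E$ be a finite-dimensional Euclidean space, $D$ a nonnegative symmetric operator on $E$, and $V\in C_b^\infty([0,\tau]\times\R^N;{\rm End}(E))$. Assume that $\|b\|_\infty\le\kappa$ and
\begin{equation}\label{FB}
\big|\nu_t\big(\<V(t,\cdot)\phi,\phi\>\big)\big|\le\kappa\|\phi\|\,[\phi]_D,\ \ t\in(0,\tau],\ \phi\in C_b^\infty(\R^N;E).
\end{equation}
Let $\dot\xi_t=\{-D+V(t,X_t)\}\xi_t$ with deterministic $\xi_0$. Then for any unit vector $e\in E$ and $m\in\N$,
$$\big|\E\<\xi_\tau,e\>^m\big|\le|\xi_0|^m\exp\big[3m^2\kappa^2\tau+2m\kappa\sqrt\tau\big].$$
\end{lem}

\begin{proof} (a) Let $D_i$ and $V_i$ act as $D$ and $V$ on the $i$-th factor of $E^{\otimes m}$. Expand $\phi\in C_b^\infty(\R^N;E^{\otimes m})$ in an orthonormal basis of the other factors and apply \eqref{FB} to each coefficient. By the Cauchy--Schwarz inequality,
\begin{equation}\label{FB2}
|\nu_t(\<V_i\phi,\phi\>)|\le\kappa\|\phi\|\,[\phi]_{D_i},\ \ 1\le i\le m.
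\end{equation}

(b) The tensor $\xi_t^{\otimes m}$ solves the linear equation with matrix $\sum_i\{-D_i+V_i(t,X_t)\}$. Let $U_{t,\tau}^y$ be its propagator from time $t$ to time $\tau$ when $X$ starts from $y$ at time $t$, and put $\phi_t(y):=\E[(U_{t,\tau}^y)^*e^{\otimes m}]$. Then
\begin{equation}\label{RP}
\E\<\xi_\tau,e\>^m=\<\xi_0^{\otimes m},\phi_0(x)\>,\qquad|\phi_\tau|=1.
\end{equation}
The noise is additive and the coefficients have bounded derivatives. So $\phi$ and its spatial derivatives are bounded and continuous, and the Feynman--Kac formula gives
$$\partial_t\phi+L\phi+\nabla_b\phi-\sum_iD_i\phi+\sum_iV_i^*\phi=0.$$
Since $L|\phi|^2=2\<\phi,L\phi\>+|\nabla\phi|^2$, we deduce from \eqref{FB2} that
\begin{align*}
\frac{\d}{\d t}\nu_t(|\phi_t|^2)&=\|\nabla\phi\|^2+2\sum_i\|D_i^{\frac12}\phi\|^2-2\nu_t(\<\nabla_b\phi,\phi\>)-2\sum_i\nu_t(\<V_i\phi,\phi\>)\\
&\ge\|\nabla\phi\|^2-2(m+1)\kappa\|\phi\|\|\nabla\phi\|\\
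&\qquad+2\sum_i\big(\|D_i^{\frac12}\phi\|^2-\kappa\|\phi\|\|D_i^{\frac12}\phi\|\big)-2m\kappa t^{-\frac12}\|\phi\|^2\\
&\ge-\Big((m+1)^2\kappa^2+\frac m2\kappa^2+2m\kappa t^{-\frac12}\Big)\nu_t(|\phi_t|^2).
\end{align*}
As $\nu_t(|\phi_t|^2)\to|\phi_0(x)|^2$ for $t\downarrow0$, this yields $|\phi_0(x)|^2\le\exp[5m^2\kappa^2\tau+4m\kappa\sqrt\tau]$. Now use \eqref{RP}.
\end{proof}

We next verify \eqref{FB} for a potential which is the derivative of a bounded map. This is where the integration by parts from the proof of \cite[Corollary 3.2]{WWZ} enters.

\begin{lem}\label{LW} Let $n\ge N$, and let $\bA$ be a nonnegative diagonal $n\times n$ matrix whose first $N$ entries are $\lambda_1,\dots,\lambda_N$. Let $F\in C_b^\infty([0,\tau]\times\R^N;\R^n)$ and $\|b\|_\infty\vee\|F\|_\infty\le\kappa$. Define the $n\times n$ matrix $G$ by $G_{jk}:=\partial_kF_j$ for $k\le N$ and $G_{jk}:=0$ for $k>N$. If $\dot w_t=\{-\bA+G(t,X_t)\}w_t$ with deterministic $w_0$, then
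$$\|w_\tau\|_p\le4\,\e^{252\,p\kappa^2\tau}|w_0|,\ \ p\ge1.$$
\end{lem}

\begin{proof} (a) Fix $t\in(0,\tau]$. For $\phi\in C_b^\infty(\R^N;\R^n)$, let $\phi'$ consist of its first $N$ components, and let
$$\delta\phi(y):=-{\rm div}\,\phi'(y)+\<Q_t^{-1}(y-\e^{-tA_N}x),\phi'(y)\>$$
be the Gaussian divergence. For scalar $f,g\in C_b^\infty(\R^N)$, integration by parts gives
\begin{equation}\label{IBP}
\nu_t\big(g\<\nabla f,\phi'\>\big)=\nu_t\big(f\{g\,\delta\phi-\<\nabla g,\phi'\>\}\big),
\end{equation}
as well as the classical identity
$$\|\delta\phi\|^2=\nu_t\Big(\<Q_t^{-1}\phi',\phi'\>+\sum_{j,k\le N}\partial_j\phi_k\,\partial_k\phi_j\Big),$$
see \cite[Section 1.3]{N}. Since $2\lambda(1-\e^{-2\lambda t})^{-1}\le2\lambda+t^{-1}$, it follows that
\begin{equation}\label{DV}
\|\delta\phi\|^2\le\|\nabla\phi\|^2+2\|\bA^{\frac12}\phi\|^2+t^{-1}\|\phi\|^2\le2[\phi]_\bA^2.
\end{equation}
Taking $(f,g)=(F_j,\phi_j)$ in \eqref{IBP} and summing over $j$, we obtain
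\begin{equation}\label{G1}
|\nu_t(\<G\phi,\phi\>)|=\big|\nu_t\big(\<F,\phi\>\delta\phi-\<F,\nabla_{\phi'}\phi\>\big)\big|\le3\kappa\|\phi\|\,[\phi]_\bA.
\end{equation}

(b) Lemma \ref{LFK} controls only one coordinate, so we turn an upper bound of $|w_t|^2$ into a coordinate. Since $\bA\ge0$,
$$\zeta_t:=|w_0|^2+2\int_0^t\<G(r,X_r)w_r,w_r\>\d r\ge|w_t|^2.$$
The process $\xi_t:=(\zeta_t,w_t\otimes w_t)$ in $E:=\R\oplus(\R^n\otimes\R^n)$ solves $\dot\xi=(-D+V)\xi$ with
\begin{align*}
D(g,\Psi)&:=\big(0,\ (\bA\otimes1+1\otimes\bA)\Psi\big),\\
V(g,\Psi)&:=\Big(2\sum_{j,k}G_{jk}\Psi_{jk},\ (G\otimes1+1\otimes G)\Psi\Big).
\end{align*}
Let $\phi=(g,\Psi)\in C_b^\infty(\R^N;E)$. Applying \eqref{G1} to the columns and to the rows of $\Psi$, as in \eqref{FB2}, we get
$$\big|\nu_t\big(\<(G\otimes1+1\otimes G)\Psi,\Psi\>\big)\big|\le6\kappa\|\phi\|\,[\phi]_D.$$
Let $\Psi_j:=(\Psi_{jk})_k$ be the $j$-th row. By the first inequality in \eqref{DV}, $\sum_j\|\delta\Psi_j\|^2\le2[\phi]_D^2$. So \eqref{IBP} gives
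\begin{align*}
\Big|\nu_t\Big(g\sum_{j,k}G_{jk}\Psi_{jk}\Big)\Big|&=\Big|\sum_j\nu_t\big(F_j\{g\,\delta\Psi_j-\<\nabla g,\Psi_j'\>\}\big)\Big|\\
&\le\kappa\|g\|\Big(\sum_j\|\delta\Psi_j\|^2\Big)^{\frac12}+\kappa\|\nabla g\|\|\Psi\|\le3\kappa\|\phi\|\,[\phi]_D.
\end{align*}
Therefore \eqref{FB} holds with $12\kappa$ in place of $\kappa$.

(c) Take $e=(1,0)$ and $m=\lceil p/2\rceil\le p$ in Lemma \ref{LFK}. As $|\xi_0|=\sqrt2|w_0|^2$,
$$\|w_\tau\|_p\le(\E\zeta_\tau^m)^{\frac1{2m}}\le2^{\frac14}|w_0|\exp\big[216\,m\kappa^2\tau+12\kappa\sqrt\tau\big].$$
It remains to note that $12\kappa\sqrt\tau\le1+36\kappa^2\tau$ and $2^{1/4}\e<4$.
\end{proof}

We return to $H$. Let $\pi_N$ be the orthogonal projection onto $H_N:={\rm span}\{e_1,\dots,e_N\}\cong\R^N$. We call $f:[0,1]\times H\to H$ \emph{regular} if $f(t,x)=\tilde f(t,\pi_Nx)$ for some $N$ and some $\tilde f\in C_b^\infty([0,1]\times H_N;H_N)$.

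For a regular drift $b$, Picard iteration gives a unique solution $\Phi_{s,t}(x)$ of \eqref{ME} for every $Z\in\Omega$. It has the flow property, is Lipschitz in $x$, and is a continuous function of $x$ and $(Z_{s,r})_{r\in[s,t]}$. In particular the random map $\Phi_{s,t}$ is independent of $\F_s$. So, by conditioning, the moment bounds below also apply to $\F_s$-measurable points and radii. Let
$$I^f_{s,t}(x):=\int_s^tS_{t-r}f(r,\Phi_{s,r}(x))\d r.$$

\begin{cor}[Dimension-free Davie estimate]\label{CD} Let $b$ be regular with $\|b\|_\infty\le K$. Then \eqref{TP} holds. Moreover, for any Lipschitz map $f:[0,1]\times H\to H$ with $\|f\|_\infty\le1$,
\begin{equation}\label{DE}
\|I^f_{s,t}(x)-I^f_{s,t}(y)\|_p\le c\sqrt{p(t-s)}\,|x-y|,\ \ x,y\in H,\ 1\le p\le(t-s)^{-1}.
\end{equation}
\end{cor}

\begin{proof} By mollifying $\pi_Nf(t,\pi_Nx)$, we see that $f$ is a pointwise limit of regular maps bounded by $1$. So we may assume that $f$ is regular. By continuity we may also assume that $v:=y-x\in H_N$, where $N$ is large enough for both $b$ and $f$.

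Let $\tau=t-s$ and $z\in H$. The process $\pi_N\Phi_{s,s+\cdot}(z)$ solves \eqref{SDE}, with the drift shifted in time. The directional derivatives $v_r:=\nabla_v\Phi_{s,r}(z)$ and $u_r:=\nabla_vI^f_{s,r}(z)$ lie in $H_N$ and satisfy
$$\dot v_r=-A_Nv_r+\nabla_{v_r}b,\qquad\dot u_r=-A_Nu_r+\nabla_{v_r}f,\qquad(v_s,u_s)=(v,0).$$
Lemma \ref{LW} with $F=b$ gives $\|v_t\|_p\le4\e^{252p\|b\|_\infty^2\tau}|v|$. Next let $a:=(p\tau)^{-1/2}$, and apply the same lemma to $w_r=(v_r,au_r)$, with $\bA=A_N\oplus A_N$, $F=(b,af)$ and $\kappa^2=K^2+a^2$. For $p\tau\le1$ it gives
$$a\|u_t\|_p\le4\,\e^{252(K^2+1)}|v|.$$
Both assertions follow by integrating over $z$ in the segment from $x$ to $y$.
\end{proof}

Finally, we record the consequences of {\bf (A)} for covering numbers. An $\eps$-net of a set is a finite subset of $H$ whose closed $\eps$-neighbourhood contains the set.

\begin{lem}\label{LN} Assume {\bf (A)}.
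\begin{enumerate}
\item[$(1)$] For $\tau\in(0,1]$, the set $S_\tau B_1$ has a $\tau$-net $\mathcal Z_\tau\subset B_1$ with $\log\#\mathcal Z_\tau\le c\tau^{-\beta}$.
\item[$(2)$] For $R\ge1$ and $n\ge0$, the set $\{x:|A^\gamma x|\le R\}$ has a $2^{-n}$-net $\mathcal N_n$ with $\log\#\mathcal N_n\le c(R)2^{n\beta}$.
\end{enumerate}
\end{lem}

\begin{proof} By {\bf (A)}, $N(\lambda):=\#\{i:\lambda_i\le\lambda\}\le c\lambda^\alpha$. A subset of $B_r$ on which $|x-\pi_Nx|\le\eps/2$ has an $\eps$-net in $B_r\cap H_N$ with at most $(1+4r/\eps)^N$ points, by the usual volume bound. For (1), take $r=1$, $\eps=\tau$ and $N=N(\tau^{-1}\log\frac2\tau)$. For (2), take $r=R\lambda_1^{-\gamma}$, $\eps=2^{-n}$ and $N=N((2^{n+1}R)^{1/\gamma})$. The logarithmic factors are absorbed since $\alpha<\alpha/\gamma<\beta$.
\end{proof}

\section{Proof of Theorem \ref{TB} for regular drifts}

In this section $b$ is regular with $\|b\|_\infty\le K$. The point is that no constant depends on $N$ or on the derivatives of $b$. With $I_{s,t}:=I^b_{s,t}$ we have
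\begin{equation}\label{DC}
\Phi_{s,t}(y)-\Phi_{s,t}(x)=S_{t-s}(y-x)+I_{s,t}(y)-I_{s,t}(x),
\end{equation}
and in particular
\begin{equation}\label{TR}
|\Phi_{s,t}(y)-\Phi_{s,t}(x)|\le|y-x|+2K(t-s).
\end{equation}
For $x\in H$ and $r>0$ define
$$\Gamma_{s,t}(x,r):=\frac1r\sup_{y\in B(x,r)}|I_{s,t}(y)-I_{s,t}(x)|,\qquad\Theta_{s,t}(x,r):=\sup_{y\in B(x,r)}|\Phi_{s,t}(y)-\Phi_{s,t}(x)|.$$
These are jointly measurable, since the suprema may be taken over $y=x+rz$ with $z$ in a countable dense subset of $B_1$. By \eqref{DC} and Lemma \ref{LN}(1), for $\tau=t-s>0$,
\begin{equation}\label{CV}
\Phi_{s,t}\big(B(x,r)\big)\subset\bigcup_{z\in\mathcal Z_\tau}B\Big(\Phi_{s,t}(x)+rz,\ r\big\{\tau+\Gamma_{s,t}(x,r)\big\}\Big).
\end{equation}
We will repeatedly use the bound
\begin{equation}\label{UB}
\Big\|\max_{1\le i\le n}|Y_i|\Big\|_p\le n^{\frac1p}\max_{1\le i\le n}\|Y_i\|_p.
\end{equation}
Thus a maximum over $\mathcal Z_\tau$ costs only a constant factor when $p\ge\tau^{-\beta}$, while \eqref{DE} gives a small factor when $p\tau$ is small. Since $\beta<1$, both can be achieved at once.

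\begin{lem}\label{LM} There is a constant $c_*\in(0,\frac14]$ such that
$$\|\Gamma_{s,t}(x,r)\|_p\le\frac14,\ \ x\in H,\ r>0,\ p\ge1,\ p(t-s)\le c_*.$$
\end{lem}

\begin{proof} Let $M(\tau,p)$ be the supremum of $\|\Gamma_{s,s+\tau}(x,r)\|_p$ over $s\in[0,1-\tau]$, $x\in H$ and $r>0$.

(a) We first show that for some constant $c_0$,
\begin{equation}\label{RC}
M(2\tau,q)\le M(\tau,q)+c_0\Big\{M(\tau,q)\big(\tau+M(\tau,q)\big)+\sqrt{q\tau}\Big\}
\end{equation}
whenever $\tau\le\frac12$ and $\tau^{-\beta}\le q\le\tau^{-1}$. Let $u=s+\tau$ and $t=s+2\tau$, and consider the $\F_u$-measurable variables
$$x_1:=\Phi_{s,u}(x),\qquad r_1:=r\{\tau+\Gamma_{s,u}(x,r)\}.$$
Since $I_{s,t}(y)=S_\tau I_{s,u}(y)+I_{u,t}(\Phi_{s,u}(y))$, the covering \eqref{CV} implies
$$r\Gamma_{s,t}(x,r)\le r\Gamma_{s,u}(x,r)+\max_{z\in\mathcal Z_\tau}\Big\{r_1\Gamma_{u,t}(x_1+rz,r_1)+|I_{u,t}(x_1+rz)-I_{u,t}(x_1)|\Big\}.$$
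For each fixed $z$, conditioning on $\F_u$ and using \eqref{DE} for $f=b/K$, we get
\begin{align*}
&\|r_1\Gamma_{u,t}(x_1+rz,r_1)\|_q\le M(\tau,q)\|r_1\|_q\le rM(\tau,q)\big(\tau+M(\tau,q)\big),\\
&\|I_{u,t}(x_1+rz)-I_{u,t}(x_1)\|_q\le cr\sqrt{q\tau}.
\end{align*}
As $(\#\mathcal Z_\tau)^{1/q}\le\e^c$, \eqref{RC} follows from \eqref{UB}.

(b) Let $\eps:=2^{(1-\beta)/2}-1>0$ and $c_1:=1\vee(2c_0/\eps)$. Choose $c_2\in(0,1)$ such that $c_0(c_2+c_1\sqrt{c_2})\le\eps/2$. We claim that for every $\tau\in(0,1]$,
\begin{equation}\label{IH}
M(\tau,p)\le c_1\sqrt{p\tau}\ \ \text{for all }p\text{ with }\tau^{-\beta}\le p\le c_2\tau^{-1}.
\end{equation}
If $l$ is the Lipschitz constant of $b$, Gronwall's lemma gives $M(\tau,p)\le\e^{l\tau}-1$. This is at most $\sqrt\tau$ for all $\tau$ below a threshold depending on $b$, and so \eqref{IH} holds for these $\tau$. It therefore suffices to pass from $\tau\le\frac12$ to $2\tau$.

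Assume \eqref{IH} for $\tau$, and let $(2\tau)^{-\beta}\le p\le c_2(2\tau)^{-1}$. Then $q:=2^\beta p$ satisfies $\tau^{-\beta}\le q\le c_2\tau^{-1}$, and in particular $\tau\le c_2$. By \eqref{RC} and the choice of $c_1,c_2$,
\begin{align*}
M(2\tau,p)\le M(2\tau,q)&\le c_1\sqrt{q\tau}\Big\{1+c_0\big(c_2+c_1\sqrt{c_2}\big)+\frac{c_0}{c_1}\Big\}\\
&\le(1+\eps)c_1\sqrt{q\tau}=c_1\sqrt{2p\tau}.
\end{align*}
This is \eqref{IH} for $2\tau$.

(c) Choose $c_*\in(0,\frac14]$ with $c_*^{1-\beta}\le c_2\wedge(4c_1)^{-2}$. If $p\ge1$ and $p\tau\le c_*$, then $q:=p\vee\tau^{-\beta}$ satisfies $q\tau\le c_*^{1-\beta}$. So \eqref{IH} gives $M(\tau,p)\le M(\tau,q)\le\frac14$.
\end{proof}

We can now prove \eqref{MX} for regular drifts. Divide $[s,t]$ into $n=\lceil p(t-s)/c_*\rceil$ equal intervals $[t_{i-1},t_i]$, and put
$$r_0:=r,\qquad r_i:=r_{i-1}\big\{1+\Gamma_{t_{i-1},t_i}(\Phi_{s,t_{i-1}}(x),r_{i-1})\big\}.$$
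By \eqref{DC}, $\Theta_{s,t}(x,r)\le r_n$. By Lemma \ref{LM} and conditioning, $\|r_i\|_p\le\frac54\|r_{i-1}\|_p$. Hence
\begin{equation}\label{MX'}
\|\Theta_{s,t}(x,r)\|_p\le2\,\e^{p(t-s)/c_*}r,\ \ p\ge1.
\end{equation}
The next lemma makes this bound uniform in the centre of the ball.

\begin{lem}\label{LH} For any $R\ge1$ there is a random variable $\Lambda_R\ge0$ with $\E\Lambda_R\le c(R)$ such that, whenever $\|Z\|_\infty\le R$,
$$|\Phi_{s,t}(x)-\Phi_{s,t}(y)|\le\Lambda_R\,\psi_\theta(|x-y|),\ \ 0\le s\le t\le1,\ x,y\in B_R.$$
\end{lem}

\begin{proof} Let $R_1:=3R+K$ and $\sigma:=\frac{1+\beta}2$, so that $\frac12<\sigma<\theta$ by \eqref{EX}. Fix an integer $\ell_0\ge2$ with $\ell_0^{\sigma-1}\le c_*$. For an integer $\ell\ge\ell_0$, let
$$O_{s,t}:=\sup\big\{|\Phi_{s,t}(x)-\Phi_{s,t}(y)|:\ x,y\in B_{R_1},\ |x-y|\le(1+2K)2^{-\ell}\big\}.$$

(a) Let $s<u\le t$ and $\tau:=(u-s)/\ell$, and let $p\ge1$ satisfy $p\tau\le c_*$. Put $t_i:=s+i\tau$. For each word $(z_1,\dots,z_\ell)\in\mathcal Z_\tau^\ell$, define $x_0:=0$, $r_0:=R_1$ and
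$$x_i:=\Phi_{t_{i-1},t_i}(x_{i-1})+r_{i-1}z_i,\qquad r_i:=r_{i-1}\big\{\tau+\Gamma_{t_{i-1},t_i}(x_{i-1},r_{i-1})\big\}.$$
For a fixed word, $(x_i,r_i)$ is $\F_{t_i}$-measurable. Since $\tau\le\frac14$, Lemma \ref{LM} gives $\|r_\ell\|_p\le R_12^{-\ell}$.

By \eqref{CV}, the balls $B(x_\ell,r_\ell)$ of all words cover $\Phi_{s,u}(B_{R_1})$. So for any pair $x,y$ in the definition of $O_{s,t}$, there is a word for which both $\Phi_{s,u}(x)$ and $\Phi_{s,u}(y)$ lie in $B(x_\ell,r_\ell+O_{s,u})$. Thus
$$O_{s,t}\le2\max_{\mathcal Z_\tau^\ell}\Theta_{u,t}(x_\ell,r_\ell+O_{s,u}).$$
Conditioning on $\F_u$ and using \eqref{MX'}, \eqref{UB} and Lemma \ref{LN}(1), we obtain
\begin{equation}\label{ST}
\|O_{s,t}\|_p\le4\exp\Big[\frac{c\ell\tau^{-\beta}}p+\frac{p(t-u)}{c_*}\Big]\big(R_12^{-\ell}+\|O_{s,u}\|_p\big).
\end{equation}

(b) Let $d_0:=1$ and $d_j:=\exp[-\beta^{1-j}]$ for $j\ge1$, so that $d_j<d_{j-1}\le\e\,d_j^\beta$. Put
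$$p_j:=\ell^\sigma d_j^{-\beta},\qquad a_j:=\sup_{0\le t-s\le d_j}\|O_{s,t}\|_{p_j}.$$
When $d_j<t-s\le d_{j-1}$, we use \eqref{ST} with $u=s+d_j$ and $p=p_j$. For this choice,
$$p\tau\le\ell^{\sigma-1}\le c_*,\qquad\frac{\ell\tau^{-\beta}}p=\ell^\sigma,\qquad p(t-u)\le\e\,\ell^\sigma.$$
Since $p_{j-1}\le p_j$, and the case $t-s\le d_j$ is covered by $a_j$, it follows that
$$a_{j-1}\le\e^{c\ell^\sigma}(R_12^{-\ell}+a_j),\ \ j\ge1.$$
There is $j\le c\log\ell$ with $d_j\le2^{-\ell}$, and for this $j$ we have $a_j\le(1+4K)2^{-\ell}$ by \eqref{TR}. Hence
\begin{equation}\label{A0}
a_0\le c(R)2^{-\ell}\exp[c\ell^\sigma\log\ell].
\end{equation}

(c) Let $Y_\ell:=(1+2K)2^{-\ell}+\max O_{s,t}$, where the maximum is over $s\le t$ in the grid $2^{-\ell}\mathbb Z\cap[0,1]$. As $(2^\ell+1)^{2/p_0}\le\e^{c\ell^\sigma}$, \eqref{UB} shows that $\E Y_\ell$ also satisfies the bound \eqref{A0}.

Let $\|Z\|_\infty\le R$, let $s\le t$ be arbitrary, and let $x,y\in B_R$ with $|x-y|\le2^{-\ell}$. We claim that
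$$|\Phi_{s,t}(x)-\Phi_{s,t}(y)|\le Y_\ell.$$
If $[s,t]$ contains no grid point, this follows from \eqref{TR}. Otherwise let $s'$ and $t'$ be its first and last grid points. Then $\Phi_{s,s'}(x)$ and $\Phi_{s,s'}(y)$ lie in $B_{R_1}$, at distance at most $(1+2K)2^{-\ell}$. So by \eqref{TR} the left side is at most $O_{s',t'}+2K2^{-\ell}$, which proves the claim.

Using \eqref{TR} for $|x-y|>2^{-\ell_0}$, we see that the desired inequality holds with
$$\Lambda_R:=1+2^{\ell_0+1}K+\sum_{\ell\ge\ell_0}\frac{Y_\ell}{\psi_\theta(2^{-\ell-1})}.$$
Finally, $\E\Lambda_R\le c(R)$ because $\theta>\sigma$.
\end{proof}

\section{Averaging along non-adapted paths}

For $R\ge1$, let $\K_R$ be the set of all $h\in C([0,1];H)$ such that
$$|A^\gamma h_t|\le R,\qquad|h_t-S_{t-s}h_s|\le R(t-s),\qquad0\le s\le t\le1.$$
The set $\{x:|A^\gamma x|\le R\}$ is compact, and $S_tx\to x$ uniformly on it as $t\downarrow0$. So $\K_R$ is compact by the Arzel\`a--Ascoli theorem. Let $\mathscr D_n$ be the family of dyadic subintervals of $[0,1]$ of length $2^{-n}$. For $J=[s,t]$ and a path $h$, let
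$$T^f_J(h):=\int_s^tS_{t-r}f(r,Z_r+h_r)\d r,\qquad T^f_J[x]:=T^f_J(S_{\cdot-s}x),\ \ x\in H.$$
For $J=[s,t]\in\mathscr D_n$ and $h\in\K_R$, let $x_J(h)$ be the first point of the net $\mathcal N_n$ in Lemma \ref{LN}(2), in a fixed enumeration, within distance $2^{-n}$ of $h_s$. It depends on $h$ only through $h_s$.

\begin{lem}\label{LA} Let $R\ge1$, and let $f:[0,1]\times H\to H$ be Lipschitz with $\|f\|_\infty\le1$. There is a random variable $\Xi_R\ge0$ with $\E\Xi_R\le c(R)$, where $c(R)$ does not depend on $f$, such that
$$\big|T^f_J(h)-T^f_J[x_J(h)]\big|\le\Xi_R\,2^{-n(1+\eta)},\ \ n\ge0,\ J\in\mathscr D_n,\ h\in\K_R.$$
\end{lem}

\begin{proof} We omit the superscript $f$. For $J=[s,t]$, the variable $T_J[x]$ equals $I^f_{s,t}(Z_s+x)$ for the flow with zero drift. So \eqref{DE} gives
\begin{equation}\label{DE'}
\|T_J[x]-T_J[x']\|_p\le c\sqrt{p(t-s)}\,|x-x'|,\ \ 1\le p\le(t-s)^{-1}.
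\end{equation}
Let $U_k$ be the maximum of $|T_{J'}[x']-T_{J'}[S_{s'-s}x]|$ over all $J=[s,t]\in\mathscr D_k$, both halves $J'=[s',t']$ of $J$, and all $(x,x')\in\mathcal N_k\times\mathcal N_{k+1}$ with
\begin{equation}\label{NB}
|x'-S_{s'-s}x|\le3R2^{-k}.
\end{equation}
There are at most $\exp[c(R)2^{k\beta}]$ terms. By \eqref{UB} and \eqref{DE'} with $p=2^{k\beta}$, we have $\E U_k\le c(R)2^{-k(1+2\eta)}$. Hence
$$\Xi_R:=2\sum_{k\ge0}2^{k(1+\eta)}U_k$$
satisfies $\E\Xi_R\le c(R)$.

For $h\in\K_R$, let $h^{(k)}$ be the path which equals $S_{\cdot-s}x_J(h)$ on $[s,t)$ for each $J=[s,t]\in\mathscr D_k$. Then $|h^{(k)}-h|\le2R2^{-k}$, so that $T_J(h^{(k)})\to T_J(h)$ for every $J$. By the definition of $\K_R$, the pair $(x_J(h),x_{J'}(h))$ satisfies \eqref{NB} whenever $J'$ is a half of $J\in\mathscr D_k$. Since the semigroup is contractive, splitting $J\in\mathscr D_n$ into intervals of $\mathscr D_{k+1}$ gives
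$$|T_J(h^{(k+1)})-T_J(h^{(k)})|\le2^{k+1-n}U_k,\ \ k\ge n.$$
As $T_J(h^{(n)})=T_J[x_J(h)]$, the assertion follows by summing over $k\ge n$.
\end{proof}

Let $\mu$ be the centred Gaussian measure on $H$ with covariance $(2A)^{-1}$, and let $\bar\mu:=\d t\otimes\mu$ on $[0,1]\times H$. The next lemma shows that no perturbation in $\K_R$ can keep the path in a small set for a long time.

\begin{lem}\label{LO} For an open set $G\subset[0,1]\times H$, the variable
$$\mathcal T_R(G):=\sup_{h\in\K_R}\int_0^11_G(r,Z_r+h_r)\d r$$
is Borel on $\Omega$. For any $R\ge1$ and $\eps>0$ there is $\eps'>0$ such that $\E\mathcal T_R(G)\le\eps$ whenever $\bar\mu(G)\le\eps'$.
\end{lem}

\begin{proof} Let $g:[0,1]\times H\to[0,1]$ be Lipschitz. Apply Lemma \ref{LA} to $f=ge_1$ and sum over $J\in\mathscr D_n$. This gives
\begin{equation}\label{OS}
\e^{-\lambda_1}\,\E\sup_{h\in\K_R}\int_0^1g(r,Z_r+h_r)\d r\le c(R)2^{-n\eta}+m_n(g),
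\end{equation}
where the finite measure $m_n$ is defined by
$$m_n(g):=\sum_{[s,t]\in\mathscr D_n}\ \sum_{x\in\mathcal N_n}\int_s^t\E g(r,Z_r+S_{r-s}x)\d r.$$
For $r>s$ we have $\sum_i\e^{-4\lambda_ir}<\infty$ and $|A^{1/2}S_{r-s}x|<\infty$. So, by the Feldman--H\'ajek theorem \cite[Chapter 2]{DZ}, the law of $Z_r+S_{r-s}x$ is equivalent to $\mu$. Hence $m_n$ is absolutely continuous with respect to $\bar\mu$.

Take Lipschitz functions $0\le g_k\uparrow1_G$. The corresponding suprema in \eqref{OS} are continuous in $Z$ and increase to $\mathcal T_R(G)$. Thus $\mathcal T_R(G)$ is Borel, and
$$\e^{-\lambda_1}\E\mathcal T_R(G)\le c(R)2^{-n\eta}+m_n(G).$$
We conclude by choosing first $n$ large and then $\eps'$ small.
\end{proof}

\section{Proofs of Theorem \ref{TA} and Theorem \ref{TB}}

\begin{proof}[Proof of Theorem \ref{TA}] (a) \emph{Choice of $\Omega_0$.} There are regular drifts $b_k$ with $\|b_k\|_\infty\le K$ which converge to $b$ in $\bar\mu$-measure. Indeed, the $\bar\mu$-conditional expectation of $\pi_Nb$ given $(t,\pi_Nx)$ converges to $b$ in $L^2(\bar\mu;H)$, and it can be mollified in these finitely many variables.

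By Lemma \ref{LO} and the outer regularity of $\bar\mu$, after passing to a subsequence we find open sets $G_k\supset\{|b_k-b|>1/k\}$ with $\E\mathcal T_k(G_k)\le2^{-k}$. Then $\mathcal T_k(G_k)\to0$ a.s. On this event, for every $R\ge1$,
\begin{equation}\label{EK}
\eps_k(R):=\sup_{h\in\K_R}\int_0^1|b_k-b|(r,Z_r+h_r)\d r\to0,
\end{equation}
since $\eps_k(R)\le k^{-1}+2K\mathcal T_k(G_k)$ for $k\ge R$.

Let $\Phi^k$ be the flow of $b_k$. Let $\Lambda_{k,R}$ be given by Lemma \ref{LH} for $b_k$, and $\Xi_{k,R}$ by Lemma \ref{LA} for $f=b_k/K$. Their expectations are bounded uniformly in $k$. So there are weights $q_R>0$ such that
$$\Sigma_k:=\sum_{R\in\N}q_R(\Lambda_{k,R}+\Xi_{k,R})$$
satisfies $\E\Sigma_k\le1$ for all $k$. By Fatou's lemma, the Borel set
$$\Omega_0:=\Big\{\lim_{k\to\infty}\mathcal T_k(G_k)=0,\ \ \liminf_{k\to\infty}\Sigma_k<\infty\Big\}$$
has probability one. Fix $Z\in\Omega_0$ and an infinite set $\N'\subset\N$ along which $\Sigma_k$ is bounded. Then
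\begin{equation}\label{BD}
\sup_{k\in\N'}(\Lambda_{k,R}+\Xi_{k,R})<\infty,\ \ R\in\N.
\end{equation}
The rest of the proof is deterministic.

(b) \emph{Admissible paths.} Fix $s\in[0,1)$ and $x\in H$. We call a path $y$ on $[s,1]$ admissible if
$$y_t=S_{t-s}x+\int_s^tS_{t-r}g_r\d r+Z_{s,t}$$
for a measurable $g$ with $|g|\le K$. All admissible paths stay in $B_R$, where $R\in\N$ is fixed with $R\ge|x|+K+2\|Z\|_\infty$. Since $\|A^\gamma S_t\|\le t^{-\gamma}$, the path $h=y-Z$ satisfies
$$|A^\gamma h_t|\le\frac R{(t-s)^\gamma}+\frac K{1-\gamma},\qquad|h_t-S_{t-u}h_u|\le K(t-u),\qquad s\le u<t\le1.$$
Given $s'\in(s,1)$, let $\chi:[0,1]\to[0,1]$ be a Lipschitz function which vanishes on $[0,\frac{s+s'}2]$ and equals $1$ on $[s',1]$. From
$$\chi_th_t-S_{t-u}(\chi_uh_u)=(\chi_t-\chi_u)h_t+\chi_u(h_t-S_{t-u}h_u)$$
we see that there is $R'\in\N$, depending on $s'$ but not on $y$, such that
\begin{equation}\label{AD}
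\chi\,(y-Z)\in\K_{R'}\ \ \text{for every admissible }y,
\end{equation}
where the left side is extended by zero to $[0,s]$.

(c) \emph{Existence.} The paths $y^k:=\Phi^k_{s,\cdot}(x)$ are admissible. Their integral terms, extended by zero to $[0,s]$, lie in the compact set $\K_{K/(1-\gamma)}$. So every subsequence of $(y^k)$ has a further subsequence converging uniformly to some $y$. As $\K_{R'}$ is closed, $\chi(y-Z)\in\K_{R'}$ as well. Therefore, for all $k$ and $m$,
\begin{align*}
\int_s^1|b_k(r,y_r^k)-b(r,y_r)|\d r\le{}&2K(s'-s)+\eps_k(R')+2\eps_m(R')\\
&+\int_{s'}^1|b_m(r,y_r^k)-b_m(r,y_r)|\d r.
\end{align*}
Let $k\to\infty$ along the subsequence, then $m\to\infty$, and then $s'\downarrow s$. By \eqref{EK} the left side tends to $0$, so $y$ solves \eqref{ME}.

(d) \emph{Uniqueness.} Let $y$ be any solution of \eqref{ME}. It is admissible. Take dyadic numbers $s',t$ with $s<s'<t\le1$, and let $n$ be so large that $[s',t]$ is a union of intervals $J_i=[t_{i-1},t_i]\in\mathscr D_n$.

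For fixed $i$ and $k$, the path $\tilde y$ which equals $y$ up to time $t_{i-1}$ and $\Phi^k_{t_{i-1},\cdot}(y_{t_{i-1}})$ afterwards is also admissible. By \eqref{AD}, $h:=\chi(y-Z)$ and $\tilde h:=\chi(\tilde y-Z)$ belong to $\K_{R'}$. They agree at time $t_{i-1}$, so $x_{J_i}(h)=x_{J_i}(\tilde h)$. Moreover,
$$y_{t_i}-\tilde y_{t_i}=T^{b-b_k}_{J_i}(h)+T^{b_k}_{J_i}(h)-T^{b_k}_{J_i}(\tilde h).$$
Hence Lemma \ref{LA} gives
$$\big|y_{t_i}-\Phi^k_{t_{i-1},t_i}(y_{t_{i-1}})\big|\le\eps_k(R')+2K\Xi_{k,R'}2^{-n(1+\eta)}.$$
We also have $|y_{s'}-\Phi^k_{s,s'}(x)|\le2K(s'-s)$. By the flow property of $\Phi^k$,
\begin{align*}
y_t-\Phi^k_{s,t}(x)={}&\sum_i\Big\{\Phi^k_{t_i,t}(y_{t_i})-\Phi^k_{t_i,t}\big(\Phi^k_{t_{i-1},t_i}(y_{t_{i-1}})\big)\Big\}\\
&+\Phi^k_{s',t}(y_{s'})-\Phi^k_{s',t}\big(\Phi^k_{s,s'}(x)\big).
\end{align*}
All points at which the flow is evaluated here lie in $B_R$. So Lemma \ref{LH} yields
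$$|y_t-\Phi^k_{s,t}(x)|\le\Lambda_{k,R}\Big\{2^n\psi_\theta\big(\eps_k(R')+2K\Xi_{k,R'}2^{-n(1+\eta)}\big)+\psi_\theta\big(2K(s'-s)\big)\Big\}.$$
We take three limits in turn. First let $k\to\infty$ in $\N'$, using \eqref{EK} and \eqref{BD}. Next let $n\to\infty$, noting that $2^n\psi_\theta(C2^{-n(1+\eta)})\to0$ for any constant $C$. Finally let $s'\downarrow s$, noting that $R$ does not depend on $s'$. We obtain
$$y_t=\lim_{\N'\ni k\to\infty}\Phi^k_{s,t}(x)$$
for every dyadic $t\in(s,1]$. As $y$ is continuous, it is uniquely determined.

(e) Denote the solution by $\Phi_{s,t}(x)$. By (c) and (d), the whole sequence converges:
\begin{equation}\label{LIM}
\Phi_{s,t}(x)=\lim_{k\to\infty}\Phi^k_{s,t}(x),\ \ Z\in\Omega_0,\ 0\le s\le t\le1,\ x\in H.
\end{equation}
This gives the asserted measurability. The flow property follows from uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}] The drifts $b_k$ constructed above satisfy $\|b_k\|_\infty\le\|b\|_\infty$. So \eqref{TP} and \eqref{MX} hold for $\Phi^k$ by Corollary \ref{CD} and \eqref{MX'}, with constants independent of $k$.

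For $Z\in\Omega_0$ and any integer $R\ge1\vee\|Z\|_\infty$, Lemma \ref{LH} and \eqref{LIM} give
$$|\Phi_{s,t}(x)-\Phi_{s,t}(y)|\le\Big(\liminf_{k\to\infty}\Lambda_{k,R}\Big)\psi_\theta(|x-y|),\ \ s\le t,\ x,y\in B_R,$$
and the lower limit is finite by \eqref{BD}. Since $\theta\in(\frac{1+\alpha}2,1)$ was arbitrary and the solution is unique, this proves (3). In particular $\Phi_{s,t}$ is continuous, so the supremum in \eqref{MX} is measurable. By \eqref{LIM}, it is at most the lower limit of the corresponding suprema for $\Phi^k$. Hence (1) and (2) follow from Fatou's lemma.
\end{proof}

\end{document}
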